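# Turaev–Viro invariants classify closed 3-manifolds, up to Funar's torus bundles

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine exactly when two closed oriented 3-manifolds have the same Turaev–Viro invariants for all spherical fusion categories. They must be orientation-preservingly homeomorphic, except that a prime summand which is a Sol torus bundle may be replaced by one whose monodromy is conjugate to it modulo every integer. We also identify the information carried by twisted triple cup products with finite coefficients.

## 1. Introduction

Unless stated otherwise, 3-manifolds are connected and oriented, and $\cong$ between them means an orientation-preserving homeomorphism. Categories are $\mathbb C$-linear. We write $\pi_M=\pi_1M$, $\hat\pi_M$ for its profinite completion, and $T_A$ for the torus bundle with monodromy $A\in SL_2(\mathbb Z)$.

Nosaka [No] studies the twisted triple cup products
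$$H^1(M;V_1)\times H^1(M;V_2)\times H^1(M;V_3)\to R,\qquad (x,y,z)\mapsto\psi\langle x\smile y\smile z,[M]\rangle, \tag{1}$$
and their relative versions, where $\psi$ is an invariant trilinear map to an abelian group $R$. His motivation comes from Chern–Simons theory and from the role of bilinear forms in classifying manifolds.

With finite coefficients, the pairings (1) are the weights of Dijkgraaf–Witten theory, which is Chern–Simons theory with a finite gauge group. That theory is the simplest case of the Turaev–Viro invariant $|M|_{\mathcal C}$ of a spherical fusion category $\mathcal C$ [BW]. The basic question about these invariants is whether they classify 3-manifolds; compare [Tu, Problem 5, p. 571].

### Previously known results

* Funar [Fu] showed that $T_A$ and $T_B$ have the same Turaev–Viro invariants if $A,B$ are conjugate in every $SL_2(\mathbb Z/m)$. This gives infinitely many non-homeomorphic pairs. He also observed that the invariants determine $\hat\pi_M$.
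* The group $\hat\pi_M$ detects the prime and JSJ decompositions and the geometry (Wilton–Zalesskii [WZ1, WZ2]). It determines $M$ up to finitely many possibilities (Liu [L1], Xu [X1]). Xu [X2] recently proved that it determines hyperbolic manifolds; see also Hou [Ho].
* Biswas and Singh [BS] used [X2] to show that finite-group colouring polynomials determine oriented knots. For quandle colourings see Darné [Da].
* Finite quotients do not classify lens spaces, $\mathbb H^2\times\mathbb R$ manifolds (Hempel [He]) or graph manifolds (Wilkes [W2]). They also ignore the orientations of prime summands. Liu [L2] showed that the $SU(2)$ and $SO(3)$ Turaev–Viro invariants separate some of Hempel's pairs and fail on others.

### New results

We prove that Funar's examples account for every failure.

**Theorem A.** *Closed 3-manifolds $M,M'$ satisfy $|M|_{\mathcal C}=|M'|_{\mathcal C}$ for every spherical fusion category $\mathcal C$ if and only if*
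$$M\cong Y\,\#\,T_{A_1}\#\cdots\#\,T_{A_r},\qquad M'\cong Y\,\#\,T_{B_1}\#\cdots\#\,T_{B_r}$$
*for some closed $Y$, some $r\ge0$, and Anosov matrices $A_i,B_i$ that are conjugate in $SL_2(\mathbb Z/m)$ for every $m$.*

Thus a closed 3-manifold with no Sol torus bundle summand is determined, with its orientation, by its Turaev–Viro invariants. It is also determined by its Reshetikhin–Turaev invariants, since $|M|_{\mathcal C}$ is the Reshetikhin–Turaev invariant of the centre $\mathcal Z(\mathcal C)$ [TV2].

**Corollary B.** *Let $W,W'$ be compact 3-manifolds with the same boundary and no Sol torus bundle summand. If they define the same vector in every Turaev–Viro TQFT, then $W\cong W'$ relative to the boundary. In particular, the coloured link invariants of modular categories classify oriented framed links in $S^3$.*

**Theorem C.** *For closed $M,M'$ the following are equivalent.*

1. *Some isomorphism $\hat\pi_M\to\hat\pi_{M'}$ preserves all pairings (1) with finite coefficients.*
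2. *Some isomorphism $\hat\pi_M\to\hat\pi_{M'}$ takes $[M]$ to $[M']$.*
3. *$M$ and $M'$ have the same twisted Dijkgraaf–Witten invariants.*

*These conditions imply $M\cong M'$ unless some prime summand is a lens space, an $\mathbb H^2\times\mathbb R$ manifold, a Sol torus bundle or a non-geometric graph manifold.*

Xu's preprint [X2] is used only for hyperbolic pieces. The main work concerns the manifolds on which finite quotients fail, and it has three steps.

* Wreath products of fusion categories show that equality of Turaev–Viro invariants passes to finite covers (§2).
* A cohomological refinement of the $SU(n)$ invariant classifies oriented lens spaces (§4.2).
* In covers of large genus, this refined invariant of a graph manifold factors asymptotically into lens space invariants, one for each JSJ torus and singular fibre (§4.3). This recovers the gluing data that finite quotients lose (§5).

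For standard facts on 3-manifolds see [AFW]. For TQFTs see [BK, Tu].

## 2. From state sums to a profinite isomorphism

An isomorphism $\Phi:\hat\pi_M\to\hat\pi_{M'}$ matches finite covers, homomorphisms to finite groups, and first cohomology classes with finite coefficients. A prime will denote the corresponding object for $M'$.

### 2.1 Graded state sums

Let $G$ be a finite group and $\mathcal C=\bigoplus_g\mathcal C_g$ a faithfully $G$-graded spherical fusion category. Triangulate a closed $M$ with $v$ vertices. The degrees of the edge labels of an admissible state form a $G$-valued 1-cocycle.

Given $\rho:\pi_M\to G$, choose a cocycle representing it. Let $Z_{\mathcal C}(M,\rho)$ be the Turaev–Viro sum over the states with these degrees, normalised by $(\dim\mathcal C_1)^{-v}$. It is an invariant of $(M,\rho)$ [TV1]. The same definition applies to disconnected manifolds with $G$-bundles. Each $\rho$ is represented by $|G|^{v-1}$ cocycles, and $\dim\mathcal C=|G|\dim\mathcal C_1$. Hence
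$$|M|_{\mathcal C}=\frac1{|G|}\sum_{\rho:\pi_M\to G}Z_{\mathcal C}(M,\rho).\tag{2}$$

We use four constructions.

**(a)** For $\omega\in H^3(G;\mathbb C^\times)$, the category $\mathrm{Vec}_G^\omega$ has $Z(M,\rho)=\langle\omega,\rho_*[M]\rangle$. In this case (2) is the Dijkgraaf–Witten invariant.

**(b)** For $f:H\to G$, the $H$-graded category $\bigoplus_h\mathcal C_{f(h)}$ has $Z(M,\rho)=Z_{\mathcal C}(M,f\rho)$.

**(c)** The category $\bigoplus_g\mathcal C_g\boxtimes\mathcal D_g$ has $Z=Z_{\mathcal C}Z_{\mathcal D}$.

**(d)** The category $\mathcal C^{\boxtimes m}\rtimes S_m$ is graded by $G\wr S_m$. A homomorphism $\rho:\pi_M\to G\wr S_m$ defines a possibly disconnected $m$-sheeted cover $\tilde M$ with a $G$-bundle $\tilde\rho$, and
$$Z_{\mathcal C^{\boxtimes m}\rtimes S_m}(M,\rho)=Z_{\mathcal C}(\tilde M,\tilde\rho).$$

Statements (a)–(c) follow directly from the definition. For (d), a simple label of prescribed degree on an edge is the same as simple labels of prescribed degrees on its $m$ lifts. The cover is trivial over each simplex, and $S_m$ acts strictly by permuting the factors. So the multiplicity space of a triangle is the tensor product of those of its lifts, and the weight of an edge or tetrahedron is the product of the weights of its lifts. The neutral component has dimension $(\dim\mathcal C_1)^m$. The two state sums therefore agree term by term. This is a three-dimensional analogue of Bantay's formula for permutation orbifolds [Ba].

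**Proposition 2.1.** *If $M,M'$ have the same Turaev–Viro invariants, there is an isomorphism $\Phi:\hat\pi_M\to\hat\pi_{M'}$ such that*
$$Z_{\mathcal C}(X,\rho)=Z_{\mathcal C}(X',\rho')\tag{3}$$
*for every finite cover $X\to M$, every $G$-graded $\mathcal C$ and every $\rho:\pi_X\to G$.*

*Proof.* Apply (2) and (b) to all subgroups of $G$. Möbius inversion shows that the sum of $Z_{\mathcal C}(M,\rho)$ over epimorphisms $\rho:\pi_M\to G$ equals the analogous sum for $M'$.

The $G$-graded categories form a monoid under (c), with unit $\mathrm{Vec}_G$. Each $\rho$ defines a character $\chi_\rho:\mathcal C\mapsto Z_{\mathcal C}(M,\rho)$ of this monoid. Distinct characters are linearly independent. So the epimorphisms from $\pi_M$ and from $\pi_{M'}$ give the same multiset of characters.

Write $\hat\pi_{M'}=\varprojlim G_j$, with finite quotient maps $\sigma_j:\pi_{M'}\to G_j$. The epimorphisms $\rho:\pi_M\to G_j$ with $\chi_\rho=\chi_{\sigma_j}$ form a nonempty finite set. By (b), these sets form an inverse system. An element of the limit is a surjection $\Phi:\hat\pi_M\to\hat\pi_{M'}$. By (b) again, $Z_{\mathcal C}(M,\sigma\Phi)=Z_{\mathcal C}(M',\sigma)$ for all $\mathcal C$ and $\sigma$.

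By symmetry there is also a surjection in the other direction. Finitely generated profinite groups are Hopfian, so $\Phi$ is an isomorphism. This proves (3) for $X=M$. For a cover of degree $m$, induce $\rho$ to $\pi_M\to G\wr S_m$ and apply (d). ∎

### 2.2 Triple cup products

Say that $\Phi$ has *degree one* if $\Phi_*[M]=[M']$ in $H_3(\hat\pi_{M'};\hat{\mathbb Z})$. Equivalently, $\rho_*[M]=\rho'_*[M']$ in $H_3(G;\mathbb Z)$ for every $\rho$ with finite target $G$. By transfer, this property passes to corresponding finite covers. By (a), the isomorphism of Proposition 2.1 has degree one.

**Lemma 2.2.** *Conditions 1–3 of Theorem C are equivalent.*

*Proof.* Condition 2 implies 1 and 3, because all the classes involved come from finite quotients. The categories $\mathrm{Vec}_G^\omega$ are closed under (b) and (c). So the proof of Proposition 2.1 for $X=M$ shows that 3 implies 2.

To show that 1 implies 2, we use the Berstein–Schwarz class [DR]. Let $I\subset\mathbb Z[G]$ be the augmentation ideal, and let $\beta\in H^1(G;I)$ be the class of $g\mapsto g-1$. The exact sequences
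$$0\to I^{\otimes(j+1)}\to\mathbb Z[G]\otimes I^{\otimes j}\to I^{\otimes j}\to0$$
have free middle terms. Hence every class in $H^3(G;\mathbb Z/m)$ equals $\psi_*(\beta^3)$ for some invariant $\psi:I^{\otimes3}\to\mathbb Z/m$. Its value on $\rho_*[M]$ is a pairing (1) with $V_i=I/mI$. For $m=|G|$, these classes separate the elements of $H_3(G;\mathbb Z)$. ∎

## 3. Consequences of degree one

We use the following known results about an isomorphism $\Phi:\hat\pi_M\to\hat\pi_{M'}$ between completions of closed 3-manifold groups.

**(Q1)** [WZ2, Theorem 2.2] The manifolds have equally many $S^1\times S^2$ summands. Their irreducible summands can be matched so that $\Phi(\hat\pi_{M_i})$ is conjugate to $\hat\pi_{M_i'}$.

**(Q2)** [WZ0, WZ1, WZ2] Let $M,M'$ be irreducible. If one is geometric, so is the other, with the same geometry. Otherwise there is a $\Phi$-equivariant isomorphism of the profinite Bass–Serre trees of the JSJ decompositions, preserving hyperbolic and Seifert types. The stabilisers are the full completions of the groups of the pieces and tori. In a hyperbolic piece, the completed cusp groups form a malnormal family.

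**(Q3)** [W1] A closed Nil or $\widetilde{SL}_2$ manifold is determined, up to unoriented homeomorphism, by its completion. For Seifert manifolds with hyperbolic base, with or without boundary, isomorphisms of completions preserve the closed fibre subgroup.

**(Q4)** [BCR, Theorem 5.1] For a cocompact Fuchsian group $\Gamma$, the conjugacy classes of maximal finite subgroups of $\Gamma$ and $\hat\Gamma$ correspond bijectively under inclusion.

**(Q5)** [X2] Every isomorphism between completions of lattices in $PSL_2(\mathbb C)$ is, up to an inner automorphism, induced by an isomorphism of the lattices.

We also use that 3-manifold groups are good in Serre's sense [AFW], and two elementary facts. First, $-1$ is not a square in $\hat{\mathbb Z}$. Second, if $\lambda\in\hat{\mathbb Z}^\times$ and $\lambda a=b$ for nonzero integers $a,b$, then $\lambda=\pm1$.

If $\Phi$ has degree one, so do the isomorphisms $\Phi_i:\hat\pi_{M_i}\to\hat\pi_{M_i'}$ given by (Q1). To see this, extend $\rho:\pi_{M_i}\to G$ trivially over the other free factors, and note that $S^1\times S^2$ summands contribute nothing to $H_3(G)$.

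*For the rest of this section, $M,M'$ are irreducible and $\Phi$ has degree one.*

### 3.1 Geometric manifolds

**Lemma 3.1.** *If $M$ is hyperbolic, Nil, $\widetilde{SL}_2$, flat, or spherical with non-cyclic group, then $M\cong M'$. If $M=T_A$ with $A$ Anosov, then $M'\cong T_B$ with $B$ conjugate to $A$ in $SL_2(\hat{\mathbb Z})$.*

*Proof.* **Hyperbolic.** By (Q5) and Mostow rigidity, $\Phi$ is induced up to conjugacy by a homeomorphism. It preserves orientation, since $[M']$ generates $H_3(\hat\pi_{M'};\hat{\mathbb Z})=\hat{\mathbb Z}$.

**Nil and $\widetilde{SL}_2$.** By (Q3) it suffices to show that the Euler numbers have the same sign. Pass to corresponding covers that are circle bundles over oriented surfaces, with Euler numbers $e,e'\neq0$. The closed fibre subgroup is the centre. Let $\Phi$ multiply the fibre class by $\lambda$ and the fundamental class of the base by $\mu$. The Hochschild–Serre spectral sequence gives $\lambda\mu=1$ from the degree, and $\lambda e=\mu e'$ from the transgression. Thus $e'=\lambda^2e$, and so $e'=e$.

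**Spherical.** Here $M'\cong\pm M$, and we may take $\pi_M\subset U(2)$. Its image in $PU(2)$ is non-cyclic, so it contains an involution. A lift of the involution has eigenvalues $z,-z$. Freeness forces these to have the same order, which is therefore divisible by 4. So $\pi_M$ has elements of order 4.

If the scalar $i$ lies in $\pi_M$, no element $g$ has eigenvalues $i,-i$, since $ig$ would have a fixed point. Hence the elements of order 4 are all scalar or all non-scalar. All covers of $M$ with fundamental group $\mathbb Z/4$ are therefore the same oriented lens space. If $M'=-M$, then $\Phi$ gives an automorphism of $\mathbb Z/4$ acting as $-1$ on $H_3(\mathbb Z/4)=\mathbb Z/4$. This is impossible, since automorphisms act by squares.

**Torus bundles.** Suppose that $M=T_A$ and $M'=T_B$ have $b_1=1$. Then $\Phi$ preserves the fibre group. It gives $P\in GL_2(\hat{\mathbb Z})$ and $\lambda\in\hat{\mathbb Z}^\times$ with
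$$PAP^{-1}=B^\lambda,\qquad\lambda\det P=1.\tag{4}$$

The six flat manifolds have different first homology groups. Three are amphichiral, and the others are the $T_A$ with $A$ of order 3, 4 or 6. For these we must exclude $B=A^{-1}$. Identify the fibre lattice with the Eisenstein or Gaussian integers, and put $f=3$ or $4$ respectively. If $\lambda\equiv-1\pmod f$, then $P$ commutes with $A$, so $\det P$ is the norm of a unit and is $1$ modulo $f$. If $\lambda\equiv1$, then $P$ is such a map composed with complex conjugation, so $\det P\equiv-1$. Both cases contradict (4).

Now let $A$ be Anosov. Then $M'$ is a Sol manifold with $b_1=1$, so it is some $T_B$. The first homology groups of $M$ and of $T_{A^2}$ determine $|2-\operatorname{tr}A|$ and $|4-(\operatorname{tr}A)^2|$. Hence $\operatorname{tr}A=\operatorname{tr}B$.

Let $\alpha$ be a common eigenvalue. For every large $m$, there is a prime of $\mathbb Q(\alpha)$ modulo which $\alpha$ has order exactly $m$ [Sc]. Reducing (4) at that prime gives $\alpha^\lambda=\alpha^{\pm1}$, so $\lambda\equiv\pm1\pmod m$. Taking $m=j!$ shows that $\lambda=\pm1$. Reversing the orientations of both fibre and base of $M'$ if necessary, we get $\lambda=\det P=1$. ∎

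### 3.2 JSJ decompositions

Let $M$ be non-geometric. By (Q2) we obtain isomorphisms $\Phi_v$ of the completed groups of the pieces, and isomorphisms
$$\varphi_T:H_1(T;\hat{\mathbb Z})\to H_1(T';\hat{\mathbb Z})$$
for the JSJ tori. Each $\Phi_v$ restricts to the adjacent $\varphi_T$, up to conjugation in the completed group of the piece.

Each $\varphi_T$ preserves the intersection form, when $T,T'$ are oriented from corresponding sides. Indeed, the Mayer–Vietoris map
$$H_3(\hat\pi_M;\hat{\mathbb Z})\to\bigoplus_TH_2(\hat\pi_T;\hat{\mathbb Z})$$
is natural for the tree isomorphism, and it sends $[M]$ to $\sum[T]$.

On a Seifert piece $v$, the map $\Phi_v$ sends the fibre $h_v$ to $\lambda_vh_v'$, where the unit $\lambda_v$ is defined up to sign. For hyperbolic bases this is (Q3). The only other piece is the twisted $I$-bundle $K$ over the Klein bottle. Its two fibre slopes are the eigenlines of the reflection by which $\pi_K$ acts on its boundary group. Both are preserved, and we choose either one.

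Call $\varphi_T$ *integral* if it maps $H_1(T;\mathbb Z)$ to $H_1(T';\mathbb Z)$. Realisation arguments related to the next lemma appear in [X1, BS].

**Lemma 3.2.** *If $M$ has a hyperbolic piece, or if some $\lambda_v=\pm1$, then $M\cong M'$.*

*Proof.* On a hyperbolic piece, (Q5) and Mostow–Prasad rigidity realise $\Phi_v$ by a homeomorphism. By malnormality it induces exactly the adjacent maps $\varphi_T$. These are therefore integral, and adjacent Seifert pieces have $\lambda=\pm1$.

Let $T$ lie between Seifert pieces $v,w$. Their fibres are independent on $T$, and preservation of the intersection form gives $\lambda_v\lambda_w=\pm1$. By connectedness, all the $\lambda_v$ are $\pm1$. So $\varphi_T$ is integral on a sublattice of finite index. Since $\hat{\mathbb Z}/\mathbb Z$ is torsion-free, every $\varphi_T$ is integral.

It remains to realise the boundary maps $\varphi_1,\dots,\varphi_b$ of each Seifert piece $X$ by a homeomorphism $X\to X'$. The homeomorphisms of the pieces will then glue, and the result preserves orientation. For $X=K$, the boundary map is $\mathrm{diag}(\pm1,\pm1)$ in the eigenbases, and all four such maps are realised.

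Suppose $X$ has hyperbolic base. Choose slopes $\alpha_i$ meeting the fibre $p_i$ times, where the $p_i$ are distinct large primes. Choose them so that the filling $Y=X(\alpha_1,\dots,\alpha_b)$ has nonzero Euler number. Fill $X'$ along the $\varphi_i\alpha_i$ to obtain $Y'$. Then $\Phi_v$ descends to an isomorphism $\hat\pi_Y\to\hat\pi_{Y'}$.

By (Q3) and uniqueness of the fibration, there is a fibre-preserving homeomorphism $Y\to Y'$. It matches the unique singular fibres of order $p_i$. These have the same oriented invariant $q_i$ modulo $p_i$, because $\varphi_i$ preserves the fibre slope and the intersection form. As $q_i\not\equiv-q_i$, the homeomorphism preserves orientation. It restricts to $X\to X'$, with boundary maps $\epsilon_i\varphi_i$ for some signs $\epsilon_i$.

If the base is orientable, the fibre is central, so all the $\epsilon_i$ agree. Reflecting both base and fibre changes their common sign. If the base is non-orientable, sliding the $i$th boundary circle around an orientation-reversing loop changes $\epsilon_i$ alone. In both cases we can make every $\epsilon_i=1$. ∎

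**Lemma 3.3.** *If $M$ is a Sol manifold and not a torus bundle, then $M\cong M'$.*

*Proof.* Both manifolds have the form $K\cup_TK$, with $\pi_M/\pi_T=D_\infty=\langle r_1,r_2\rangle$. Passing to corresponding torus bundle covers shows that $\Phi(\hat\pi_T)$ is commensurable with $\hat\pi_{T'}$. They are equal, because $\hat D_\infty$ has no nontrivial finite normal subgroup.

The Anosov argument above, applied to the double covers, shows that $r_1r_2\mapsto(r_1'r_2')^{\pm1}$. Every involution of $\hat D_\infty$ is conjugate to one of the two generators. So after conjugating and renumbering, $r_i\mapsto r_i'$. Thus $\Phi$ preserves the amalgam, and $\varphi_T$ preserves the intersection form as before.

The four eigenlines of $r_1,r_2$ are distinct, since $r_1r_2$ is Anosov. The map $\varphi_T$ sends their generators to multiples of the corresponding generators by units $\lambda_1,\dots,\lambda_4$. The intersection form gives $\lambda_i\lambda_j=\pm1$ for $i\ne j$. Hence $\lambda_1^2=1$ and $\lambda_i=\pm\lambda_1$. So $\lambda_1\varphi_T$ is integral and preserves both the intersection form and the eigenlines. It extends over both copies of $K$. ∎

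Lemmas 2.2 and 3.1–3.3, with (Q1) and geometrisation, prove **Theorem C**.

## 4. Refined $SU(n)$ invariants

Put $\mathbf e(t)=\exp(2\pi it)$. Throughout, $n$ is even and
$$\kappa\equiv n\pmod{2n^2},\qquad\kappa>n.$$
Let $\mathcal B$ be the unitary modular category of $SU(n)$ at level $k=\kappa-n$. Let $\tau$ be its Reshetikhin–Turaev invariant, normalised by $\tau(S^1\times S^2)=1$.

### 4.1 The refinement

The simple objects of dimension one are the $J^s$, $s\in\mathbb Z/n$, with highest weights $k\omega_s$. All other simple objects have dimension greater than one. The twist of $J^s$ is $\mathbf e(ks(n-s)/2n)=1$. So these objects form a ribbon subcategory $\mathrm{Rep}(\mathbb Z/n)$.

Consequently, the invariant of a closed $X$ containing a link coloured by powers of $J$ depends only on the class $x\in H_1(X;\mathbb Z/n)$ of the link. Denote it by $\tau(X;x)$. Define $\tau(X,\xi)$, for $\xi\in H^1(X;\mathbb Z/n)$, by
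$$\tau(X;x)=\sum_\xi\mathbf e(\xi(x)/n)\,\tau(X,\xi).$$
This is a cohomological refinement of the kind studied in [Bl]. It is multiplicative under connected sum, up to the constant $\tau(S^3)$. On $S^1\times S^2$ it is the constant $1/n$.

**Lemma 4.1.** *Suppose $\Phi$ satisfies (3). For every finite cover $X$ of $M$, there is $\gamma\ne0$ such that $\tau(X',\xi')=\gamma\,\tau(X,\xi)$ for all $\xi$.*

*Proof.* Let $\mathcal A=\bigoplus_sJ^s$, a commutative separable algebra in $\mathcal B$. Let $\mathcal C$ be its fusion category of bimodules. By [Sa] and [Mü],
$$\mathcal Z(\mathcal C)\simeq\mathcal Z(\mathcal B)\simeq\mathcal B\boxtimes\mathcal B^{\rm rev},$$
where $Y\in\mathcal Z(\mathcal B)$ has underlying bimodule $Y\otimes\mathcal A$. The category $\mathcal C$ is Morita equivalent to $\mathcal B$, hence pseudo-unitary. Give it its positive spherical structure. These equivalences are then ribbon equivalences.

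The bimodule underlying $J^s\boxtimes J^t$ is $J^{s+t}\otimes\mathcal A\cong\mathcal A$, the unit of $\mathcal C$. Half-braidings on the unit are tensor automorphisms of the identity functor. So these $n^2$ objects define a faithful grading of $\mathcal C$ by $(\mathbb Z/n)^2$. They are the objects $(\mathbf 1,\chi)$ whose half-braiding on $\mathcal C_g$ is the scalar $\chi(g)$, for the characters $\chi$ of this group.

The state sum of $\mathcal C$ with a $\mathcal Z(\mathcal C)$-coloured link equals the corresponding Reshetikhin–Turaev invariant of $\mathcal Z(\mathcal C)$ [TV2, Theorem 17.1]. A component coloured $(\mathbf1,\chi)$ changes no multiplicity space. It contributes only half-braiding scalars, whose product is $\chi$ of the holonomy along the component. So inserting the link multiplies each term of (2) by these character values.

Fourier inversion, with suitable coordinates on the grading group, now gives
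$$Z_{\mathcal C}\big(X,(\xi_1,\xi_2)\big)=n^2\,\tau(X,\xi_1)\,\overline{\tau(X,\xi_2)}.$$
These numbers determine $\tau(X,\cdot)$ up to a phase. Apply (3). ∎

### 4.2 Lens spaces

Let $L$ be obtained by gluing two solid tori by $U=\begin{pmatrix}a&*\\c&d\end{pmatrix}\in SL_2(\mathbb Z)$, with $c>0$. Identify $H_1(L)=\mathbb Z/c$ using the first core. The second core represents $\pm a^{\pm1}$. The oriented manifold depends only on $c$ and on $a$ modulo $c$, and is unchanged when $a$ is inverted modulo $c$.

For $s\not\equiv0\pmod c$, put
$$t_L(s)=t_{c,a}(s)=\frac{(-1)^s\exp(-\pi i as^2/c)}{\sin(\pi s/c)\,\sin(\pi as/c)}.$$
This depends only on $a$ and $s$ modulo $c$. The opposite orientation convention conjugates all the formulas below and does not affect the argument.

**Lemma 4.2.** *Fix $n$ divisible by $2c$. Then $\tau(L)\ne0$ for large $\kappa$, and for $s\not\equiv0\pmod c$,*
$$\lim_{\kappa\to\infty}\kappa\,\frac{\tau(L;s)}{\tau(L)}=-\frac{\pi in}{2c}\,t_L(s).$$
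*Consequently $\tau(L,\eta)/\tau(L)\to1/c$ for every $\eta\in H^1(L;\mathbb Z/n)$.*

*Proof.* Let $P=\mathbb Z^n/\mathbb Z(1,\dots,1)$ be the weight lattice, with
$$\langle x,y\rangle=\sum x_iy_i-\frac1n\sum x_i\sum y_i.$$
Let $Q$ be the root lattice and $\delta=(n-1,\dots,0)$. Label simple objects by highest weight plus $\delta$. Up to a nonzero scalar, $U$ acts on the torus space by the matrix
$$R_{\alpha\beta}=\sum_{w\in S_n}\operatorname{sgn}w\sum_{\nu\in Q/cQ}\mathbf e\!\left(\frac{a|\alpha+\kappa\nu|^2-2\langle\alpha+\kappa\nu,w\beta\rangle+d|\beta|^2}{2c\kappa}\right).$$
This is the formula of Hansen and Takata [HT], extending Jeffrey [Je]. It is also the antisymmetrisation of Shintani's formula for the Weil representation [Sh].

Up to a nonzero factor independent of $s$, we have $\tau(L;s)=R_{\delta+k\omega_s,\delta}$. In $P$, the vector $\delta-n\omega_s$ is a cyclic permutation of $\delta$, with sign $(-1)^{s(n-s)}=(-1)^s$. By antisymmetry in $\alpha$,
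$$R_{\delta+k\omega_s,\delta}=(-1)^sR_{\delta+\kappa\omega,\delta},$$
where $\omega$ is a vector with $s$ ones and $n-s$ zeros.

Since $c\mid\kappa$ and $Q$ is even, the sum over $\nu$ is a character sum. It vanishes unless $y_w=(a\delta-w\delta)/c$ lies in $P$. Also $|\omega|^2=s(n-s)/n$, so our congruences give $\mathbf e(a\kappa|\omega|^2/2c)=\mathbf e(-as^2/2c)$. Thus $\tau(L;s)$ is proportional to
$$(-1)^s\,\mathbf e\!\left(\frac{-as^2}{2c}\right)\sum_{w:\,y_w\in P}\operatorname{sgn}w\ \mathbf e(\langle\omega,y_w\rangle)\ \mathbf e\!\left(\frac{-\langle\delta,w\delta\rangle}{c\kappa}\right).$$

Index coordinates by $x\in\{0,\dots,n-1\}$, writing $\delta=(x)_x$ and $w\delta=(w(x))_x$. The condition $y_w\in P$ says that $w(x)\equiv ax+b\pmod c$ for a single $b\in\mathbb Z/c$. In that case $y_w$ is represented by the integer vector $((ax+b-w(x))/c)_x$. Summing its coordinates gives
$$\langle\omega,y_w\rangle\equiv-\frac{sb}c+\frac{(a-1)s}{2c}\pmod1.$$

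Put $m=n/c$, which is even. Write $x=r+cj$ with $0\le r<c$ and $0\le j<m$, and let $[\,\cdot\,]$ denote the residue in $\{0,\dots,c-1\}$. The permutations belonging to $b$ are
$$w(r+cj)=[ar+b]+c\,\sigma_r(j),\qquad\sigma_r\in S_m.$$
Since $m$ is even, $\operatorname{sgn}w=\prod_r\operatorname{sgn}\sigma_r$. Moreover
$$\langle\delta,w\delta\rangle=mD_b+c^2\sum_{r,j}j\sigma_r(j)+\text{const},\qquad D_b=\sum_{r=0}^{c-1}r\,[ar+b].$$
The sum over each $\sigma_r$ is the Vandermonde determinant $\det\big(\mathbf e(-cjl/\kappa)\big)_{0\le j,l<m}$. It is nonzero and independent of $b$ and $s$. So, up to a nonzero factor independent of $s$, the invariant $\tau(L;s)$ equals
$$(-1)^s\,\mathbf e\!\left(\frac{-as^2+(a-1)s}{2c}\right)\sum_{b\in\mathbb Z/c}\mathbf e\!\left(\frac{-sb}c\right)\mathbf e\!\left(\frac{-mD_b}{c\kappa}\right).\tag{5}$$

For $s=0$ this tends to $c$. For $s\not\equiv0$, expand the last factor in $1/\kappa$. The constant terms sum to zero. For the linear term, put $\zeta=\mathbf e(1/c)$. Then
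$$\sum_b\zeta^{-sb}D_b=\Big(\sum_rr\zeta^{asr}\Big)\Big(\sum_rr\zeta^{-sr}\Big)=\frac{c^2}{(\zeta^{as}-1)(\zeta^{-s}-1)}=\frac{c^2\,\mathbf e(-(a-1)s/2c)}{4\sin(\pi s/c)\sin(\pi as/c)}.$$
Substituting in (5) gives the limit. The last assertion follows by Fourier inversion. ∎

**Lemma 4.3.** *Let $c>1$ and let $u$ be a unit modulo $c$. Suppose $t_{c,a}(s)=t_{c,a'}(us)$ for all $s\not\equiv0$. Then, modulo $c$, either $u\equiv\pm1$ and $a'\equiv a$, or $u\equiv\pm a$ and $aa'\equiv1$. In particular, the two lens spaces are orientation-preservingly homeomorphic.*

*Proof.* Squaring the identity at $s=1$ and comparing arguments gives $a\equiv a'u^2$. Choose integer representatives with $u$ odd and $a=uv$, where $v=a'u$. The identity becomes
$$\sin u\theta\,\sin v\theta=\sin\theta\,\sin uv\theta\qquad\text{for all }\theta\in\tfrac\pi c\mathbb Z,$$
both sides being zero when $\theta\in\pi\mathbb Z$. Equivalently,
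$$\cos(u-v)\theta+\cos(uv+1)\theta=\cos(u+v)\theta+\cos(uv-1)\theta.$$

The functions $\cos j\theta$, for $j\in(\mathbb Z/2c)/\pm$, are linearly independent. Also $uv+1\not\equiv\pm(uv-1)\pmod{2c}$, since $c>1$ and $uv$ is a unit modulo $c$. Therefore
$$uv+1\equiv\pm(u+v),\qquad uv-1\equiv\pm(u-v)\pmod{2c}.$$
Subtracting gives $u\equiv\pm1$ or $v\equiv\pm1\pmod c$. These are the two stated cases. ∎

### 4.3 The large genus limit

A *plumbing* is a closed 3-manifold cut along a nonempty family of tori into solid tori and products $\Sigma\times S^1$, with $\Sigma$ oriented of positive genus. Each side of a torus $T$ determines a slope, namely the meridian or the fibre. We require the two slopes to differ. Filling $T\times I$ along them gives a lens space $L_T$, possibly $S^3$.

A *tower* is a sequence of plumbings $X_j$ in which the orders $|H_1(L_T)|$ are bounded and $E_j/g_j\to0$. Here $E_j$ is the number of tori, and $g_j$ is the least genus of a product piece.

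Consider a family $\eta=(\eta_T)$ with $\eta_T\in H^1(L_T;\mathbb Z/n)\subset H^1(T;\mathbb Z/n)$. Call it *balanced* if it has total value zero on the oriented boundary $\partial\Sigma$ of each product piece. Put
$$\tau(X\,|\,\eta)=\sum_{\xi:\ \xi|_T=\eta_T\text{ for all }T}\tau(X,\xi).$$

**Lemma 4.4.** *Let $(X_j)$ be a tower. Fix $n$ divisible by all the numbers $2|H_1(L_T)|$, and then fix a sufficiently large $\kappa$. There are constants $C_j\ne0$ such that, uniformly in balanced $\eta$,*
$$\tau(X_j\,|\,\eta)=C_j\,(1+o(1))\prod_T\tau(L_T,\eta_T)\qquad(j\to\infty).$$
*Every factor on the right is nonzero for large $j$.*

*Proof.* Only finitely many pairs $(L_T,\eta_T)$ occur. By Lemma 4.2, for our fixed large $\kappa$ there is $\epsilon>0$ with all $|\tau(L_T,\eta_T)|\ge\epsilon$.

Inserting $J$-coloured curves in $T\times I$ defines a unitary representation $x\mapsto W_x$ of $H_1(T;\mathbb Z/n)$ on the torus space. The number $\tau(X\,|\,\eta)$ is obtained by inserting at each torus the orthogonal projector
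$$\Pi_T=n^{-2}\sum_x\mathbf e(-\eta_T(x)/n)\,W_x.$$

For a boundary torus of a piece, let $v_\alpha$ be the unit vector given by the solid torus whose meridian is the distinguished slope and whose core has colour $\alpha$. A solid torus piece contributes $v_{\mathbf 1}$. By the Verlinde formula, a product piece contributes, up to a phase,
$$\tau(S^3)^{\chi(\Sigma)}\sum_\alpha(\dim\alpha)^{\chi(\Sigma)}\,v_\alpha\otimes\cdots\otimes v_\alpha,$$
with cores oriented as $\partial\Sigma$. The prefactors and the gluing anomalies are independent of $\eta$ and of the colours, so we discard them.

First take the terms in which every colour is a power of $J$. We have $v_{J^s}=W_{s\partial}v_{\mathbf1}$, where $\partial$ is the relevant component of $\partial\Sigma$. On the image of $\Pi_T$, this operator is the scalar $\mathbf e(s\eta_T(\partial)/n)$. Since $\eta$ is balanced, these scalars multiply to one on each piece. If there are $V$ product pieces, these terms therefore sum to $n^V\prod_T\tau(L_T,\eta_T)$.

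Let $r$ be the number of simple objects, and let $d_*>1$ be the least dimension of a non-invertible one. The matrix coefficient at each torus has modulus at most one, and $\chi(\Sigma)\le-g_j$. So the remaining terms have total modulus at most $r^Vd_*^{-g_j}$. Since $V\le2E_j$, the relative error is at most $(r^2/\epsilon)^{E_j}d_*^{-g_j}$, which tends to zero. ∎

**Towers over graph manifolds.** A non-geometric graph manifold has a finite cover $X$ whose JSJ pieces are all products $\Sigma\times S^1$, with $\Sigma$ oriented of positive genus [KL]. Every further cover has the same property.

For odd $d$, each such $\Sigma$ has a $d$-fold cover in which every boundary circle has connected preimage. Indeed, assign $d$-cycles to the boundary circles. Their product is even, hence a commutator in $S_d$, and this commutator can be assigned to a handle.

Take the product of this cover with the $d$-fold cover of $S^1$. Each boundary torus is then covered with lattice $dH_1(T)$, so the covers of the pieces glue to a cover $X_d\to X$. It has the same JSJ graph and the same lens spaces as $X$, and its genera tend to infinity. We call $(X_d)$ the *standard tower* over $X$.

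## 5. The remaining summands

Let $\Phi$ be as in Proposition 2.1, and let $\Phi_i$ be the induced isomorphisms for the irreducible summands $M_i$.

### 5.1 Isolating a summand and a torus

**Lemma 5.1.** *Let $n$ be sufficiently divisible, and then let $\kappa$ be sufficiently large. If $X$ is any finite cover of some $M_i$ and $\tau(X,\cdot)$ is not identically zero, then $\tau(X',\xi')=\gamma\,\tau(X,\xi)$ for all $\xi$, with a constant $\gamma\ne0$.*

*Proof.* We first show that every $M_l$ has a finite cover $U_l$ with $\tau(U_l,\cdot)\not\equiv0$.

* If $M_l$ is spherical, take $S^3$.
* If $M_l$ is virtually fibred, the cyclic covers of a fibred cover have invariants $\operatorname{tr}F^j$, up to phases. Here $F$ is an invertible operator on a nonzero space, so some such trace with $j\geq1$ is nonzero.
* Otherwise, by [Ag, PW], $M_l$ is a non-geometric graph manifold or an $\widetilde{SL}_2$ manifold. In the first case use a standard tower. In the second use circle bundle covers of growing genus, each cut along the boundary of one fibred solid torus. Apply Lemma 4.4 with $\eta=0$.

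Replace $U_i$ by $X$. Since $\pi_M$ is a free product, it acts on a finite set whose restriction to each $\pi_{M_l}$ is a union of copies of $\pi_{M_l}/\pi_{U_l}$. One orbit defines a cover of $M$. This cover is a connected sum of copies of the $U_l$, including $X$, and of $S^1\times S^2$.

The corresponding cover of $M'$ is the analogous sum of the $U_l'$. Restriction of cohomology classes to these summands commutes with the $\Phi_l$. Apply Lemma 4.1 and the connected sum formula. Fix classes with nonzero invariant on all summands except one copy of $X$, and vary the class on that copy. ∎

Let $X,X'$ be corresponding covers of $M_i,M_i'$. We consider two kinds of plumbing structure on them:

* JSJ decompositions whose pieces are products of positive genus;
* Seifert fibrations over orientable hyperbolic orbifolds of positive genus, cut along the boundaries of neighbourhoods of all singular fibres.

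In both cases $\Phi_i$ matches the pieces and the tori. More precisely, it matches the closures of the images of their fundamental groups, up to conjugacy. It also preserves the closed fibre subgroups. This follows from (Q2) and (Q3) in the first case, and from (Q3) and (Q4) in the second, where $H_1(L_T)$ is the cone group.

We therefore obtain isomorphisms $\bar\varphi_T:H_1(L_T)\to H_1(L_{T'})$. Corresponding product pieces have the same genus, as one sees from the first Betti numbers of the bases.

**Proposition 5.2.** *Let $(X_j)$ and $(X_j')$ be corresponding towers of one of these two kinds. Suppose each $X_j$ contains a torus $T$ for which $\bar\varphi_T$ is a fixed isomorphism $\bar\varphi:H_1(L)\to H_1(L')$, with $L,L'$ fixed. Then $t_{L'}\circ\bar\varphi=t_L$.*

*Proof.* Using the handles, choose a class in $H^1(X_j;\mathbb Z/2)$ that vanishes on all the tori and is nonzero on every product piece. In the resulting double cover $\tilde X_j$, each product piece has connected preimage and each torus has two homeomorphic lifts. The same holds in $\tilde X_j'$. Both sequences are still towers.

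Fix $n$ sufficiently divisible and $\kappa$ large. Given $\theta\in H^1(L;\mathbb Z/n)$, let $\eta$ equal $\theta$ and $-\theta$ on the two lifts of $T$, and zero on all other tori. This family is balanced. So is the corresponding family $\eta'$, which is built in the same way from $\theta'=\theta\bar\varphi^{-1}$.

By Lemmas 4.4 and 5.1, for large $j$ we have
$$\frac{\tau(\tilde X_j\,|\,\eta)}{\tau(\tilde X_j\,|\,0)}=\frac{\tau(\tilde X_j'\,|\,\eta')}{\tau(\tilde X_j'\,|\,0)}.$$
A lens space has an orientation-preserving involution acting as $-1$ on $H_1$, so $\tau(L,-\theta)=\tau(L,\theta)$. Letting $j\to\infty$ therefore gives
$$\left(\frac{\tau(L,\theta)}{\tau(L,0)}\right)^2=\left(\frac{\tau(L',\theta')}{\tau(L',0)}\right)^2.$$

By Lemma 4.2, both ratios are close to one for large $\kappa$, so they are equal. Fourier inversion gives $\tau(L;x)/\tau(L)=\tau(L';\bar\varphi x)/\tau(L')$. Multiply by $\kappa$ and let $\kappa\to\infty$. ∎

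### 5.2 Three cases

**Proposition 5.3.** *If $N=M_i$ is a lens space, a non-geometric graph manifold or an $\mathbb H^2\times\mathbb R$ manifold, then $N\cong N'$.*

*Proof.* **Lens spaces.** Lemmas 4.2 and 5.1, with $X=N$, give $t_{N'}\circ\Phi_i=t_N$. Apply Lemma 4.3.

**Graph manifolds.** Pass to corresponding covers whose JSJ pieces are all products of positive genus. The tree isomorphism is equivariant for open subgroups. So in any corresponding covers the maps $\varphi_T$ are restrictions of those downstairs, and a piece above $v$ has the same unit $\pm\lambda_v$.

Choose a JSJ torus $T$, with fibres $h,\ell$ on its two sides. Write $\varphi_Th=\lambda h'$ and $\varphi_T\ell=\mu\ell'$. By Lemma 3.2, it suffices to prove that $\lambda=\pm1$.

Fix $c\ge2$, and consider the corresponding lattices
$$\Lambda=\{xh+y\ell:x\equiv y\bmod c\},\qquad\Lambda'=\{xh'+y\ell':\lambda^{-1}x\equiv\mu^{-1}y\bmod c\}.$$
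The completed torus group embeds in the completed manifold group. Hence there is a finite cover $X$ in which a lift of $T$ has lattice exactly $\Lambda$. Its counterpart has lattice $\Lambda'$. The primitive fibres in these lattices are $ch,c\ell$ and $ch',c\ell'$, so both lens spaces $L,L'$ have first homology of order $c$.

In $L$, the class $h+\ell$ represents the core of both solid tori, so $a\equiv\pm1$. In $L'$, the class with $x=1$ represents the core of the solid torus with meridian $c\ell'$. With these generators, $\bar\varphi$ is multiplication by $\lambda$.

In the standard tower over $X$, both lattices are simply multiplied by $d$. Thus $L$, $L'$ and $\bar\varphi$ are unchanged. Proposition 5.2 and Lemma 4.3 give $\lambda\equiv\pm1\pmod c$. Since this holds for every $c$, we have $\lambda=\pm1$.

**$\mathbb H^2\times\mathbb R$ manifolds.** Both Euler numbers are zero. By (Q3), $\Phi_i$ induces an isomorphism of the completed base groups. It preserves the orientation subgroup, whose preimage is the centraliser of the fibre. By (Q4), applied to that subgroup, it matches the cone points and their orders. The first Betti numbers of the bases also agree, so the base orbifolds are homeomorphic.

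It remains to show that matched singular fibres, with oriented invariants $(p,q)$ and $(p,q')$, satisfy $q\equiv q'\pmod p$. For this we may pass to the orientation covers of the bases.

The fibre $h$ now has infinite order in $H_1(N)$. For a large prime $d\equiv q\pmod p$, there is a homomorphism $\pi_N\to\mathbb Z/d$ that is nonzero on $h$. Its counterpart is nonzero on $h'$. The associated covers have the same bases as before, and their invariants are $q/d$ and $q'/d$ modulo $p$. So we may assume $q\equiv1$, and must prove $q'\equiv1$.

Let $\Gamma$ be the base group and $\langle x\rangle$ the chosen cone group. Take nested torsion-free normal subgroups $\Gamma_j$ of finite index with trivial intersection, and put $G_j=\Gamma/\Gamma_j$. Let $X_j$ be the cover of $N$ pulled back from $\Gamma_j\langle x\rangle$. A neighbourhood of the chosen singular fibre lifts homeomorphically to $X_j$, and likewise for $X_j'$. All cone orders of $X_j$ divide $p$.

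We check that $(X_j)$ is a tower. For $1\ne y\in\langle x\rangle$, the number of fixed points of $y$ on $\mathbb H^2/\Gamma_j$ is $O(|C_{G_j}(y)|)$, where $C_{G_j}(y)$ is the centraliser. This is $o(|G_j|)$, because $y$ has an infinite conjugacy class in $\Gamma$. So the base of $X_j$ has $o(|G_j|)$ cone points. Its orbifold Euler characteristic is a fixed negative multiple of $|G_j|$, so its genus grows linearly in $|G_j|$, as required.

The lens spaces at the chosen singular fibres are $L(p,1)$ and $L(p,q')$, up to a common orientation convention. By Proposition 5.2 and Lemma 4.3, they are orientation-preservingly homeomorphic. Hence $q'\equiv1$. The classification of oriented Seifert manifolds gives $N\cong N'$. ∎

## 6. Proofs of Theorem A and Corollary B

*Proof of Theorem A.* Suppose all the invariants agree, and take $\Phi$ from Proposition 2.1. By (Q1), it matches the prime summands, and the isomorphisms $\Phi_i$ have degree one. By geometrisation, Lemmas 3.1–3.3 and Proposition 5.3 cover every irreducible summand. They give $M_i\cong M_i'$ except for Anosov torus bundles. For these, Lemma 3.1 gives monodromies conjugate in $SL_2(\hat{\mathbb Z})$.

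Conversely, $|T_A|_{\mathcal C}=|T_B|_{\mathcal C}$ whenever $A,B$ are conjugate in every $SL_2(\mathbb Z/m)$. This is [Fu, Proposition 1.1], a consequence of the congruence theorem of Ng and Schauenburg. The formula $|X\#Y|_{\mathcal C}=\dim\mathcal C\cdot|X|_{\mathcal C}|Y|_{\mathcal C}$ completes the proof. ∎

*Proof of Corollary B.* The closed case is Theorem A, so assume the boundary is nonempty. We first check that the double $W\cup\overline W$ has no Sol torus bundle summand. Its prime summands are closed summands of $W$, their mirror images, copies of $S^1\times S^2$, and doubles of irreducible manifolds with nonempty incompressible boundary. If a double of the last kind has solvable group, its half is $T^2\times I$ or $K$, and the double is flat. The same applies to $W'$.

Since $W$ and $W'$ define the same vectors, the gluing axiom and Theorem A give
$$W\cup\overline W\cong W'\cup\overline W,\qquad W\cup\overline{W'}\cong W'\cup\overline{W'}.$$
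So the formal difference $W-W'$ pairs to zero with itself in the universal gluing pairing. Calegari, Freedman and Walker [CFW] proved that, in dimension three, only the zero vector has this property. Hence $W\cong W'$ relative to the boundary.

For a framed oriented link, the invariants coloured by simple objects of $\mathcal Z(\mathcal C)$ are the coordinates of the vector of its exterior. Its boundary is parametrised by meridians and longitudes, so a homeomorphism relative to the boundary extends to an equivalence of links. ∎

The proof uses infinitely many families of categories. It does not decide how much is determined by a single family, such as the $SU(2)$ invariants.

## References

[Ag] I. Agol, *The virtual Haken conjecture*, Doc. Math. 18 (2013).

[AFW] M. Aschenbrenner, S. Friedl, H. Wilton, *3-manifold groups*, EMS, 2015.

[Ba] P. Bantay, *Characters and modular properties of permutation orbifolds*, Phys. Lett. B 419 (1998).

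[BCR] M. Bridson, M. Conder, A. Reid, *Determining Fuchsian groups by their finite quotients*, Israel J. Math. 214 (2016).

[BK] B. Bakalov, A. Kirillov Jr., *Lectures on tensor categories and modular functors*, AMS, 2001.

[Bl] C. Blanchet, *Hecke algebras, modular categories and 3-manifolds quantum invariants*, Topology 39 (2000).

[BS] I. Biswas, S. Singh, *Recognizing oriented knots from finite quotients with one marked element*, arXiv:2610.13260.

[BW] J. Barrett, B. Westbury, *Invariants of piecewise-linear 3-manifolds*, Trans. AMS 348 (1996).

[CFW] D. Calegari, M. Freedman, K. Walker, *Positivity of the universal pairing in 3 dimensions*, J. AMS 23 (2010).

[Da] J. Darné, *Profinite rigidity and quandle colourings*, arXiv:2610.06485.

[DR] A. Dranishnikov, Y. Rudyak, *On the Berstein–Svarc theorem in dimension 2*, Math. Proc. Cambridge Philos. Soc. 146 (2009).

[Fu] L. Funar, *Torus bundles not distinguished by TQFT invariants*, Geom. Topol. 17 (2013); numbering as in arXiv:1101.0509.

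[He] J. Hempel, *Some 3-manifold groups with the same finite quotients*, arXiv:1409.3509.

[Ho] Y. Hou, *Cubical residual complexes and profinite rigidity of real hyperbolic lattices*, arXiv:2609.16020.

[HT] S. K. Hansen, T. Takata, *Reshetikhin–Turaev invariants of Seifert 3-manifolds for all classical simple Lie algebras*, J. Knot Theory Ramifications 13 (2004).

[Je] L. Jeffrey, *Chern–Simons–Witten invariants of lens spaces and torus bundles, and the semiclassical approximation*, Comm. Math. Phys. 147 (1992).

[KL] M. Kapovich, B. Leeb, *3-manifold groups and nonpositive curvature*, GAFA 8 (1998).

[L1] Y. Liu, *Finite-volume hyperbolic 3-manifolds are almost determined by their finite quotient groups*, Invent. Math. 231 (2023).

[L2] Y. Liu, *On Hempel pairs and Turaev–Viro invariants*, arXiv:2303.14775.

[Mü] M. Müger, *From subfactors to categories and topology II*, J. Pure Appl. Algebra 180 (2003).

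[No] T. Nosaka, *Twisted cohomology pairings of knots III; triple cup products*, arXiv:1808.08532.

[PW] P. Przytycki, D. Wise, *Mixed 3-manifolds are virtually special*, J. AMS 31 (2018).

[Sa] P. Schauenburg, *The monoidal center construction and bimodules*, J. Pure Appl. Algebra 158 (2001).

[Sc] A. Schinzel, *Primitive divisors of the expression $A^n-B^n$ in algebraic number fields*, J. Reine Angew. Math. 268/269 (1974).

[Sh] T. Shintani, *On construction of holomorphic cusp forms of half integral weight*, Nagoya Math. J. 58 (1975).

[Tu] V. Turaev, *Quantum invariants of knots and 3-manifolds*, de Gruyter, 1994.

[TV1] V. Turaev, A. Virelizier, *On 3-dimensional homotopy quantum field theory I*, Internat. J. Math. 23 (2012).

[TV2] V. Turaev, A. Virelizier, *Monoidal categories and topological field theory*, Birkhäuser, 2017.

[W1] G. Wilkes, *Profinite rigidity for Seifert fibre spaces*, Geom. Dedicata 188 (2017).

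[W2] G. Wilkes, *Profinite rigidity of graph manifolds and JSJ decompositions of 3-manifolds*, J. Algebra 502 (2018).

[WZ0] H. Wilton, P. Zalesskii, *Profinite properties of graph manifolds*, Geom. Dedicata 147 (2010).

[WZ1] H. Wilton, P. Zalesskii, *Distinguishing geometries using finite quotients*, Geom. Topol. 21 (2017).

[WZ2] H. Wilton, P. Zalesskii, *Profinite detection of 3-manifold decompositions*, Compos. Math. 155 (2019).

[X1] X. Xu, *Profinite almost rigidity in 3-manifolds*, arXiv:2410.16002.

[X2] X. Xu, *Profinite rigidity in lattices of $\mathrm{PSL}(2,\mathbb C)$*, arXiv:2608.07350.
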